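\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs,enumitem,url}

\newtheorem{theorem}{Theorem}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\eps{\varepsilon}
\newcommand\SP{\mathsf{SP}}
\newcommand\OPT{\mathsf{OPT}}
\newcommand\Cand{\mathsf{Cand}}
\newcommand\scr{\mathsf{sc}}
\newcommand\E{\mathbb E}
\newcommand\tf{\tilde f}

\title{Approximating most vital edges and barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give polynomial-time polylogarithmic approximations for lengthening a shortest path with a limited blocking budget. In undirected planar graphs we approximate the $k$ most vital edges while deleting at most $k$ edges. In arbitrary undirected graphs we delete at most $(1+\eps)k$ edges. In a polygonal domain with any number of holes we approximate the most vital barriers of a given total length, using $1+\eps$ times that length. The main tool is a multiscale rounding that produces many cuts which share their deleted edges but few of their other edges.
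\end{abstract}

\section{Introduction}

We study the following question:
\begin{quote}\sl
An adversary may delete edges of a network, or build barriers in a polygonal domain, up to a given budget. Can it efficiently make the shortest path between two given points nearly as long as the budget allows?
\end{quote}
In graphs this is the problem of \emph{most vital edges}, also called \emph{shortest path interdiction}, and it dates from the 1980s~\cite{ball,corley}. Kostitsyna, L\"offler, Polishchuk and Staals~\cite{klps} carried it over to polygonal domains. They solved it in simple polygons and proved several versions with holes hard. They left open the version with holes in which the budget bounds the total length of the barriers.

If edges can be lengthened continuously at linear cost, the problem is polynomial~\cite{fh}. With deletions it is NP-hard even in planar graphs~\cite{fluschnik}, and in general graphs it is NP-hard to approximate within a factor below~$2$~\cite{khachiyan}. Lee~\cite{lee} ruled out every constant factor, even when the budget may be exceeded by a constant factor. He assumed the Unique Games Conjecture, of which a proof has recently been announced~\cite{ugc}.

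Algorithms have lagged far behind. For the companion \emph{length-bounded cut} problem, which asks to reach a prescribed distance with the fewest deletions, Baier et al.~\cite{baier} gave an $O(n^{2/3})$-approximation for unit lengths and a matching gap for the natural linear program. Better results are known when the distance or the treewidth is small~\cite{bazgan,ck,kolman}. Pan and Schild~\cite{ps}, who treat directed graphs, list any nontrivial approximation of shortest path interdiction as open even in the planar case. We know of no published subpolynomial approximation in the undirected case either.

\paragraph{Taxonomy.} We consider four versions, each with a budget $B$:
\begin{description}
\item[Graph] Delete edges of an undirected graph to maximize the $s$-$t$ distance.
\item[Pairs] Delete edges so that each of many given pairs is at distance at least $\Lambda$.
\item[Planar] The first version, in a planar graph.
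\item[Polygon] Place segment barriers in a polygonal domain to maximize the $s$-$t$ distance. A barrier costs its length.
\end{description}

\paragraph{Overview of the results.} Section~\ref{sec:graphs} contains the rounding procedure and applies it to the first two versions. Section~\ref{sec:planar} removes the excess over the budget in planar graphs, which gives a true approximation algorithm. Section~\ref{sec:polygons} treats polygonal domains, giving an approximate answer to the question of~\cite{klps}. Table~\ref{tab} lists the guarantees. The exponents are large ($140$ for the logarithm in the first column), and we have not tried to optimize them.

\begin{table}[h]
\centering
\begin{tabular}{lcccc}
\toprule
 & Graph & Pairs & Planar & Polygon\\
\midrule
Cost & $(1+\eps)B$ & $B\log^{O(1)}m$ & $B$ & $(1+\eps)B$\\
Loss in distance & $(\eps^{-1}\log m)^{O(1)}$ & $\log^{O(1)}m$ & $\log^{O(1)}m\cdot\log 2B$ & $\log^{O(1)}(m/\eps)$\\
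Theorem & \ref{thm:graph} & \ref{thm:pairs} & \ref{thm:planar} & \ref{thm:polygon}\\
\bottomrule
\end{tabular}
\caption{Here $m$ is the size of the graph or polygon. The algorithms are randomized, succeed with high probability, and run in time polynomial in the input size and $1/\eps$.}
\label{tab}
\end{table}

\section{Preliminaries}\label{sec:prelim}

Let $G$ be a connected undirected graph with $m$ vertices and edges in total. Each edge has a rational length $\ell_e\ge0$ and a cost $c_e\in\{1,2,\dots,\infty\}$, and $B$ is a positive integer. We write $\SP_F(u,v)$ for the distance in $G-F$, and $\OPT$ for the maximum of $\SP_F(s,t)$ over all $F$ with $c(F)\le B$. The set of edges leaving a vertex set $X$ is $\delta(X)$. Throughout, $0<\eps\le1/2$ and $\log$ is binary.

A minimum cut computation settles whether $\OPT=\infty$. If $0<\OPT<\infty$, one of the numbers $2^j\ell_e$ with $0\le j\le\log m$ lies in $(\OPT/2,\OPT]$. We try them all, so we may assume that such a \emph{target} $\Lambda$ is known.

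In the geometric version, $P$ is a polygonal domain with $m$ vertices and $s,t$ are interior points. Some rule must prevent a tiny barrier from enclosing $s$. We use protected zones, an option that~\cite{klps} mentions as an alternative to its own model. The zones are disjoint open axis-parallel squares of side $2r_0$ centered at $s$ and $t$, in general position. Let $P^\circ$ be $P$ without the zones. A \emph{barrier set} $W$ is a finite union of closed segments in $P^\circ$, and $|W|$ is its length. Now $\SP_W(s,t)$ is the infimum of the lengths of $s$-$t$ paths in $P\setminus W$, and $\OPT$ is its supremum over $|W|\le B$.

We use Bourgain's theorem in the following form.
\begin{lemma}[\cite{bourgain,llr}]\label{lem:bourgain}
For every pseudometric $d$ on at most $n$ points there is a random nonempty subset $A$ such that $\E|d(u,A)-d(v,A)|=\Omega(d(u,v)/\log n)$ for all $u,v$.
\end{lemma}

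We also use the ellipsoid method~\cite{gls} in the ``round or cut'' manner of Carr et al.~\cite{carr}. Let $\mathcal P$ be a nonempty polytope defined by inequalities of polynomial bit size. Suppose that a routine, given a point, either accepts it or returns an inequality of polynomial bit size that is valid for $\mathcal P$ and violated by the point. Then polynomially many calls produce an accepted point.

\section{Algorithms for undirected graphs}\label{sec:graphs}

We first separate the edges into soft ones, which can be deleted but have no length, and hard ones, which have length but cannot be deleted. A solution then corresponds to a labeling $g$ of the vertices by distances, and a linear program supplies something like an average of labelings. Cutting this average at one threshold is cheap, but yields only distance~$1$. Cutting it at many thresholds pays for new soft edges each time. We need many cuts that have their soft edges in common, and not their hard edges.

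To get them near a vertex $r$, we split the range of labels into a short window around $g(r)$ and the rest. The window accounts for almost all the variation of $g$ along nearby hard edges. Since it is short, it accounts for little of the variation along soft edges. So we round the outer part once for all cuts, round the inner part afresh for many groups of cuts, and recurse in both parts. Different vertices use different pivots $r$, and the choice of pivot is rounded by the same procedure.

Sections~\ref{sub:labelings} and~\ref{sub:lp} set up the linear program, and Section~\ref{sub:round} rounds it. Sections~\ref{sub:hard} and~\ref{sub:soft} analyze the two kinds of edges, and Section~\ref{sub:alg} assembles the algorithms.

\subsection{Labelings}\label{sub:labelings}

Let $n=\lceil m/\eps\rceil^C$ for a large constant $C$, and let $\kappa=\lceil\eps^{-1}\log^{10}n\rceil$. Let $D$ be the least integer with $\kappa^{2D}\ge2m\kappa^5$, and put
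\[
L=\kappa^{2D+9},\qquad \gamma=\kappa^{-6},\qquad \rho_k=\kappa^{2(D-k)}/\gamma\quad(0\le k\le D).
\]
Replace each edge $e$ by a \emph{soft} edge of length $0$ and cost $c_e$, followed by a path of $\min\{L,\lceil\ell_eL/\Lambda\rceil\}$ undeletable \emph{hard} edges of length~$1$. Contract the soft edges that cost more than $B$. For large $C$, the numbers $\kappa$, $L$ and the size of the new graph are at most $n$.

Distance at least $\Lambda$ in the old graph implies distance at least $L$ in the new one. Rounding up adds at most $m$ to a simple path. Hence new distance at least $L/\kappa^{14}\ge2m$ implies old distance at least $\Lambda/(2\kappa^{14})$. We work in the new graph from now on.

The remaining parameters are $N=\lceil10\log n\rceil$, the least integer $J$ with $(\kappa/2)^J\ge n^2\kappa N$, and
\[
q=\lceil\log(2\kappa^{J+1})\rceil,\qquad R=q(4q+4)+1,\qquad \theta_{\min}=N\kappa^{-J},\qquad x_0=1/(n\kappa).
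\]
Then $D,J=O(\log n/\log\kappa)$, $q=O(\log n)$ and $2^{D+J}\theta_{\min}\le x_0$. We use freely that $\kappa$ exceeds any quantity that is $O(\log^9n)$.

A \emph{labeling} consists of a set $F$ of soft edges and a function $g$ from the vertices to $\{0,\dots,L\}$. The function must change by at most $1$ along hard edges and must be constant along soft edges outside $F$. Let $x_e$ be the indicator of $e\in F$.

For $k<D$, the \emph{$k$-cells} are the intervals $[j\rho_{k+1},(j+1)\rho_{k+1})$ with $j\in\mathbb Z$. Fix a labeling, a vertex $r$ and a \emph{level} $i\in\{0,\dots,q\}$. Define $h_{k,i,r}:\mathbb R\to[1,2^i]$ as follows. At a cell endpoint at distance $j\rho_{k+1}$ from the $k$-cell of $g(r)$, its value is $2^{\min(i,j)}$. In between it is linear. Put
\[
H_{k,i,r}(v)=h_{k,i,r}(g(v)).
\]
On each closed cell the slope of $h_{k,i,r}$ is at most its minimum there divided by $\rho_{k+1}$, in absolute value. So every labeling satisfies the following, where we omit the indices $k,i$ and $e=uv$ is taken in either orientation:
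\begin{enumerate}[label=(L\arabic*),series=lp]
\item $x_e\ge0$ and $H_r(r)=1$. Moreover, $|H_r(u)-H_r(v)|$ is at most $2^ix_e$ for soft $e$, and at most $H_r(u)/\rho_{k+1}$ for hard $e$.
\end{enumerate}
For $i\ge1$, the \emph{window} $W_{k,i}(r)$ is the union of the $k$-cells within $(q+1-i)(2q+2)$ cells of the cell of $g(r)$. It has at most $R$ cells. We set $W_{k,0}(r)=\emptyset$.

\begin{observation}\label{obs:nested}
For every vertex $y$ and $i\ge1$, we have $W_{k,i}(r')\subseteq W_{k,i-1}(r)$ unless $H_{k,i,r'}(y)=2^i$ or $H_{k,i-1,r}(y)=2^{i-1}$.
\end{observation}
\begin{proof}
If neither equality holds, then $i\ge2$, and the cells of $g(r)$ and $g(r')$ are both within $q$ cells of the cell of $g(y)$.
\end{proof}

\subsection{The linear program}\label{sub:lp}

We now regard $x$ and $H$ as real variables satisfying (L1). The rest of the program depends on their values, through a few candidate pivots for each vertex. We choose these by random shifts, as in Miller, Peng and Xu~\cite{mpx}. For each $k<D$ and $i\ge1$, give every vertex $r$ an integer shift $Z_r\ge0$, and define
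\[
\scr_r(v)=H_{k,i,r}(v)-Z_r,\qquad \Cand_{k,i}(v)=\{r:\scr_r(v)\le1+\min\nolimits_{r'}\scr_{r'}(v)\}.
\]
At level $0$ all vertices have the same single candidate, chosen arbitrarily, and $H_{k,0,r}\equiv1$.

\begin{lemma}\label{lem:cand}
In expected polynomial time we can find shifts such that $|\Cand_{k,i}(v)|\le N$, and $H_{k,i,r}(v)\le N$ for all $r\in\Cand_{k,i}(v)$.
\end{lemma}
\begin{proof}
Draw the shifts independently with $\Pr[Z_r\ge j]=2^{-j}$. Since $\scr_v(v)\le1$, every candidate has $H_r(v)\le2+Z_r$. Sort the vertices by their score at $v$, and condition on the set of the first $N$ and on the identity and score of the next one. By memorylessness, each of the first $N$ independently beats that score by at least $2$ with probability at least $1/4$. So $v$ has more than $N$ candidates with probability at most $(3/4)^N$. By a union bound, both conclusions hold everywhere with probability at least $1/2$.
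\end{proof}

\paragraph{Nodes.} A \emph{node} $\nu$ has a \emph{generation} $k$, a number $\theta>0$, and a function $a:\mathbb R\to[-1,1]$ that depends on the labeling. If $k<D$, then $a$ is constant on $k$-cells. There are two kinds of \emph{roots}:
\begin{itemize}
\item The \emph{main root} has generation $0$, $\theta=1$ and $a=\kappa^{-3}\mathbf 1_{[0,L)}$.
\item The \emph{test root} $(k,i,r)$, for $k<D$ and $i\ge1$, has generation $k+1$, $\theta=N2^{-i}$ and $a=2^{-i}\rho_{k+1}h'_{k,i,r}$.
\end{itemize}
Put $p=\kappa^{-3}$ for the main root and $p=1$ for test roots, so that $|a|\le p$.

A node is a \emph{leaf} if $k=D$ or $\theta\le\theta_{\min}$. Any other node has two children for each \emph{split} $(i,r)$, where $0\le i\le q$:
\begin{itemize}
\item The \emph{inner child} $\eta(i,r)$ has generation $k+1$, number $\theta$ and function $a\mathbf 1_{W_{k,i}(r)}$.
\item The \emph{outer child} $\zeta(i,r)$ has generation $k$, number $\theta/\kappa$ and function $a-a\mathbf 1_{W_{k,i}(r)}$.
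\end{itemize}
A node \emph{lives at} $v$ if each vertex $r$ used to define it, in its root or in a split, is a candidate of $v$ for the corresponding $k$ and $i$. The depth is at most $D+J$, and a node has at most $2qN+2\le\kappa$ children living at $v$. So only $n^{O(1)}$ nodes live at some vertex, and we discard all others.

A \emph{plan at $v$} is a binary tree obtained from a root living at $v$ by choosing, at each non-leaf reached, one split whose children live at $v$. A \emph{stage} of a plan is the set of its nodes with given $k$ and $\theta$. No node of a stage is an ancestor of another, so their functions have disjoint supports.

\paragraph{Constraints.} For a node $\nu$ of generation $k$, an edge $e=uv$ and a level $i\ge1$, a labeling defines
\[
f_\nu(v)=\int_{-\infty}^{g(v)}a,\qquad
w_\nu(e)=\Bigl|\int_{g(u)}^{g(v)}|a|\Bigr|,\qquad
\sigma_{\nu,i}(r,r')=\frac1{\rho_{k+1}}\int_{W_{k,i}(r')\setminus W_{k,i-1}(r)}|a|,
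\]
the last one for $k<D$. We make these quantities variables, for all $v,e,r,r'$, and impose the following constraints.
\begin{enumerate}[resume*=lp]
\item $w,\sigma\ge0$ and $|f_\nu(u)-f_\nu(v)|\le w_\nu(e)$. For every split, $f_\nu=f_\eta+f_\zeta$ and $w_\nu=w_\eta+w_\zeta$.
\item The main root has $w(e)\le\rho_0x_e$ for soft $e$ and $w(e)\le1$ for hard $e$. The test root $(k,i,r)$ has $f=2^{-i}\rho_{k+1}(H_{k,i,r}-2^i)$, with $w(e)\le2\rho_{k+1}x_e$ for soft $e$ and $w(e)\le2^{-i}H_{k,i,r}(u)$ for hard $e$.
\item For hard $e$, the outer children of $\nu$ satisfy
\[
w_{\zeta(i-1,r)}(e)\le w_{\zeta(i,r')}(e)+\sigma_{\nu,i}(r,r'),\qquad w_{\zeta(q,r)}(e)\le2^{-q}H_{k,q,r}(u).
\]
\item For every stage $\mathcal S$ of generation $k<D$ of every plan, and all $i,r,r',y$,
\[
\sum_{\nu\in\mathcal S}\sigma_{\nu,i}(r,r')\le pR\,2^{-i}\bigl(H_{k,i,r'}(y)+2H_{k,i-1,r}(y)\bigr).
\]
\item For soft $e$ and every stage $\mathcal S$ whose generation $k$ exceeds that of the root of its plan,
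\[
\sum_{\nu\in\mathcal S}w_\nu(e)\le p\,qNR\,\rho_k\,x_e .
\]
\end{enumerate}

\begin{lemma}\label{lem:valid}
For any candidate sets of size at most $N$, every labeling satisfies (L2)--(L6).
\end{lemma}
\begin{proof}
(L2) and (L3) follow from the definitions and the bound on the slope of $h$.

In (L4), if $g(u)\ne g(v)$, the unit interval between them lies in one cell. If this cell is outside $W_{k,i-1}(r)$, then it is either outside $W_{k,i}(r')$ or counted by $\sigma_{\nu,i}(r,r')$. If it is outside $W_{k,q}(r)$, then $H_{k,q,r}(u)=2^q$.

By disjointness of supports, the sum in (L5) is at most $pR$. By Observation~\ref{obs:nested}, it vanishes unless the right-hand side is at least $pR$.

In (L6), the supports are disjoint and lie in windows $W_{k-1,i}(r)$ of candidates of one vertex. There are at most $qN$ such windows, each of length at most $R\rho_k$.
\end{proof}

\begin{lemma}\label{lem:lp}
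Suppose we are given polynomially many linear side constraints on $(x,H)$ that hold in expectation for some random labeling. In expected polynomial time we can find shifts as in Lemma~\ref{lem:cand} and values of all variables satisfying the side constraints and (L1)--(L6). If the random labeling always has $g(s)=0$ and $g(t)=L$, we can also require $f(s)=0$ and $f(t)=\rho_0$ for the main root.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the convex hull of the vectors $(x,H)$ of all labelings, intersected with the side constraints. In the second case, use only labelings with $g(s)=0$ and $g(t)=L$.

Given a point $(x,H)$, check (L1) and the side constraints. If they hold, choose shifts by Lemma~\ref{lem:cand} and build (L2)--(L6). The maximum over all plans of a sum in (L5) or (L6) satisfies a recursion over the nodes: take the node's own term, if any, plus the maximum over splits of the two children's values. So auxiliary variables express these constraints by a linear system of polynomial size.

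If $(x,H)$ extends to a solution of this system, accept. Otherwise a basic Farkas certificate gives an inequality on $(x,H)$ that the point violates. By Lemma~\ref{lem:valid} it is valid for $\mathcal P$, whichever candidates were used. Apply the ellipsoid method.
\end{proof}

From here on all variables have the values given by Lemma~\ref{lem:lp}. We use only the constraints, and do not assume that the values come from labelings.

\subsection{Rounding}\label{sub:round}

We produce $\kappa^{2D}$ correlated \emph{copies}, indexed by $\tau\in\{1,\dots,\kappa^2\}^D$. A \emph{$k$-block} is a maximal set of copies that agree in their first $k$ coordinates. It has $\gamma\rho_k$ elements.

For each node $\nu$ living at $v$ we define a value $\tf_\nu(v,\tau)$. It is a multiple of the \emph{step} $P_\nu=\gamma\theta\rho_k$, obtained by applying the map
\[
y\mapsto P_\nu\lfloor y/P_\nu+U\rfloor,\qquad U\text{ uniform in }[0,1),
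\]
to an \emph{input} $y$. This map preserves the expected distance between any two inputs.

At a leaf the input is $f_\nu(v)$, and $U$ is drawn separately for each copy. At a non-leaf, one $U$ is drawn for each $k$-block, and the input is found in three steps.
\begin{enumerate}
\item \emph{Pivots.} The node has private duplicates of all test roots $(k,i,r)$ and their descendants. For each level $i\ge1$ and $r\in\Cand_{k,i}(v)$, evaluate the duplicate recursively and put $\tilde H_r=2^i+2^i\tf(v,\tau)/\rho_{k+1}$. The pivot $r_i$ is the candidate minimizing $\tilde H_r-Z_r+\xi_{i,r}$, with ties broken in a fixed order. Here $\xi_{i,r}$ is uniform in $[0,1/2]$ and drawn once per $k$-block. Let $r_0$ be the candidate of level~$0$.
\item \emph{Split.} Let $i$ be the largest level with $\sigma_{\nu,i}(r_{i-1},r_i)>\theta/(2q\kappa)$, or $0$ if there is none. Choose the split $(i,r_i)$.
\item \emph{Input.} The input is $\tf_\eta(v,\tau)+\tf_\zeta(v,\tau)$ for the two children of this split.
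\end{enumerate}
All draws are independent across nodes, duplicates and blocks, and are shared by all vertices. In particular, the pivots of $\nu$ are independent of the values of its children.

We have $P_\eta=P_\nu/\kappa^2$ and $P_\zeta=P_\nu/\kappa$. Induction and (L2) therefore give
\begin{equation}\label{eq:err}
|\text{input}-f_\nu(v)|\le2.5P_\nu/\kappa,\qquad|\tf_\nu(v,\tau)-f_\nu(v)|\le2P_\nu,\qquad|\tilde H_r-H_r(v)|\le2\gamma N.
\end{equation}

\begin{observation}\label{obs:lazy}
At a non-leaf, $\tf_\nu(v,\cdot)$ takes at most two values on a $k$-block, and it takes two with probability at most $5/\kappa$. Each value $\tf_\nu(v,\tau)$ can be computed in expected polynomial time.
\end{observation}
\begin{proof}
By \eqref{eq:err} the inputs lie in a known interval of length $5P_\nu/\kappa$. With probability at least $1-5/\kappa$ the rounding map is constant on it, and then no recursion is needed. Otherwise we make at most $qN+2$ recursive calls. So a call spawns fewer than $1/2$ calls in expectation. Random numbers are generated on demand, bit by bit, and stored.
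\end{proof}

Call $u$ and $v$ \emph{close} at $(k,i)$ if $|H_{k,i,r}(u)-H_{k,i,r}(v)|\le\gamma N$ for all $r\in\Cand_{k,i}(u)\cup\Cand_{k,i}(v)$. By (L1) and $\rho_{k+1}\ge1/\gamma$, the ends of a hard edge are always close. The ends of a soft edge are close if $2^ix_e\le\gamma N$.

\begin{lemma}\label{lem:pivot}
Fix a non-leaf of generation $k$ living at $u$, a $k$-block and a level $i\ge1$. There is an event $A_i$, depending only on the numbers $\xi_{i,r}$, with $\Pr[A_i]\le12\gamma N^3$ and the following properties.
\begin{enumerate}[label=(\alph*)]
\item Outside $A_i$, the pivot $r_i$ of $u$ is constant on the block.
\item Suppose the node also lives at a vertex $v$ close to $u$, and their pivots $r_i$ differ in copy $\tau$. Then $A_i$ occurs, and the test root of some common candidate has $\tf(u,\tau)\ne\tf(v,\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A_i$ be the event that two of the numbers $\scr_r(u)+\xi_{i,r}$, for $r\in\Cand_{k,i}(u)$, are within $6\gamma N$ of each other. Each pair contributes probability at most $24\gamma N$. Part (a) follows from~\eqref{eq:err}.

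For (b), the score of a pivot of $u$ is within $1/2+4\gamma N$ of the minimum at $u$. By closeness, its score at $v$ is within $1/2+6\gamma N\le1$ of the minimum at $v$. The same holds with $u$ and $v$ exchanged. So both pivots are minimizers over the common candidates, and they can differ only if some $\tilde H_r$ differs. All the quantities compared are within $3\gamma N$ of $\scr_r(u)+\xi_{i,r}$, so the pivots agree outside $A_i$.
\end{proof}

For a node living at both ends of $e=uv$, we say that copy $\tau$ \emph{cuts} $e$ if $\tf_\nu(u,\tau)\ne\tf_\nu(v,\tau)$.

\subsection{A hard edge is cut by few copies}\label{sub:hard}

Fix a hard edge $e=uv$. Call a node \emph{fit} if it lives at $u$ and $v$ and has $w_\nu(e)\le\theta$. By (L3), the main root and the test roots of common candidates are fit.

If a fit node chooses the same split $(i,r_i)$ at $u$ and $v$, then both children are fit. For the inner child this follows from (L2). For the outer child, apply (L4) along the pivots of $u$:
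\[
w_\zeta(e)\le\sum_{j>i}\sigma_{\nu,j}(r_{j-1},r_j)+2^{-q}N\le\frac\theta{2\kappa}+\frac{\theta_{\min}}{2\kappa}\le\frac\theta\kappa .
\]

\begin{lemma}\label{lem:hard}
With probability at least $1-2e^{-\kappa}$, there are at most $\kappa^5$ copies in which the main root cuts $e$ or gives $u$ and $v$ different pivots at some level.
\end{lemma}
\begin{proof}
Put $\lambda=\kappa^{-4}$. Consider a fit node $\nu$ of generation $k$ and a $k$-block $\beta$. Let $n_\nu$ be the number of copies in $\beta$ that cut $e$. We prove, from the leaves up, that for every $\tau\in\beta$,
\begin{equation}\label{eq:hard}
\E\bigl[|\tf_\nu(u,\tau)-\tf_\nu(v,\tau)|\,e^{\lambda n_\nu}\bigr]\le C_k\theta,\qquad C_k=(1+5/\kappa)^{D-k+1}\le2 .
\end{equation}
A nonzero difference is at least $P_\nu$, so \eqref{eq:hard} implies
\begin{equation}\label{eq:mgf}
\E\bigl[\mathbf 1[\tau\text{ cuts }e]\,e^{\lambda n_\nu}\bigr]\le\frac2{\gamma\rho_k},\qquad
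\E e^{\lambda n_\nu}\le1+\lambda\E[n_\nu e^{\lambda n_\nu}]\le1+2\lambda .
\end{equation}

At a leaf, the copies cut $e$ independently, each with probability at most $\theta/P_\nu=1/|\beta|$. The left side of \eqref{eq:hard} is then at most $\theta\exp(\lambda+e^\lambda-1)\le C_k\theta$.

At a non-leaf, define a \emph{part} to be a fit child or a fit private test root, together with one block of its own generation inside $\beta$. There are at most $5qN\kappa^2$ parts, and they are independent. Let $X$ be the sum of their counts. By \eqref{eq:mgf},
\[
\E e^{\lambda X}\le(1+2\lambda)^{5qN\kappa^2}\le1+1/\kappa .
\]
If a copy has different pivots at $u$ and $v$, it is counted in $X$ by Lemma~\ref{lem:pivot}(b). If it has equal pivots and cuts $e$, it is counted through a chosen child. Thus $n_\nu\le X$. Since $X$ is independent of the shift $U$ of $\nu$, it suffices to bound $\E[\Delta e^{\lambda X}]$, where $\Delta$ is the distance between the two inputs in copy $\tau$.

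When the splits agree, $\Delta$ is at most the sum of the differences of the two chosen children. Each child is independent of the choice of split and of the other parts. Summing over the splits, this case contributes at most
\[
(C_{k+1}\theta+2\theta/\kappa)\,\E e^{\lambda X}.
\]
When the splits differ, $\Delta\le\theta+5P_\nu/\kappa\le2P_\nu$. By Lemma~\ref{lem:pivot}(b), for some level $i$ the event $A_i$ occurs and one of at most $N$ test roots cuts $e$ in copy $\tau$. The event $A_i$ is independent of all parts. By \eqref{eq:mgf}, this case contributes at most
\[
2P_\nu\cdot qN\cdot12\gamma N^3\cdot\frac2{\gamma\rho_{k+1}}\cdot2=96qN^4\kappa^{-4}\theta\le\theta/\kappa .
\]
The total is at most $(1+5/\kappa)C_{k+1}\theta$, which proves \eqref{eq:hard}. At the main root, Markov's inequality gives $\Pr[X>\kappa^5]\le2e^{-\kappa}$.
\end{proof}

\subsection{A soft edge is rarely cut by any copy}\label{sub:soft}

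Fix a soft edge $e=uv$ and put $\hat x=x_e+x_0$. Consider a node $\nu$ of generation $k$ living at $u$ and $v$, and a $k$-block. Let $I_\nu$ be the union of the intervals between $\tf_\nu(u,\tau)$ and $\tf_\nu(v,\tau)$, over the copies $\tau$ of the block that cut $e$. Put $M_\nu=\E|I_\nu|/\rho_k$. Since $I_\nu$ is a union of grid intervals of length $P_\nu$,
\begin{equation}\label{eq:some}
\Pr[\text{some copy of the block cuts }e]\le M_\nu/(\gamma\theta).
\end{equation}

\begin{lemma}\label{lem:soft}
The following hold for nodes living at $u$ and $v$.
\begin{enumerate}[label=(\alph*)]
\item At a non-leaf, the probability that $u$ and $v$ have different pivots of level $i$ in some copy of a given block is at most $2^i\hat x/\gamma$.
\item Test roots have $M_\nu\le\kappa^3\hat x$, and the main root has $M_\nu\le(1+\eps/4)\hat x$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use downward induction on the generation. Part (a) for generation $k$ uses (b) for generation $k+1$. Part (b) for generation $k$ uses (a) for generations at least $k$.

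\emph{Part (a).} If $u$ and $v$ are not close, the bound exceeds $1$. Otherwise apply Lemma~\ref{lem:pivot}(b), and apply \eqref{eq:some} to at most $N$ test roots on $\kappa^2$ blocks each. The probability is at most
\[
12\gamma N^3\cdot N\kappa^2\cdot\frac{\kappa^3\hat x}{\gamma N2^{-i}}=12N^3\kappa^5\,2^i\hat x\le2^i\hat x/\gamma .
\]

\emph{Part (b).} Write $w_\nu=w_\nu(e)$. By \eqref{eq:err} we always have $|I_\nu|\le w_\nu+4P_\nu$. In generation $D$ a block is a single copy, so $\E|I_\nu|\le w_\nu$. Call a node \emph{terminal} if $k=D$ or $\theta\le\kappa\theta_{\min}$. Then
\begin{equation}\label{eq:term}
M_\nu\le w_\nu/\rho_k+\theta_{\min}\qquad\text{for terminal }\nu .
\end{equation}
Now let $\nu$ be non-terminal, so that neither it nor its outer children are leaves. Let $\mathcal D$ be the event that $u$ and $v$ choose different splits in some copy of the block.

\emph{Different splits.} Consider the triples $(i,r,r')$ with $r\in\Cand_{k,i-1}(y)$ and $r'\in\Cand_{k,i}(y)$ for some $y\in\{u,v\}$. There are at most $2qN^2$ of them. Let $j$ be the largest level of a triple with $\sigma_{\nu,i}(r,r')>\theta/(2q\kappa)$. If there is none, $\mathcal D$ is impossible. Otherwise the split depends only on the pivots of levels at most $j$, so (a) gives $\Pr[\mathcal D]\le2^{j+1}\hat x/\gamma$. In both cases
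\begin{equation}\label{eq:E}
4\gamma\theta\Pr[\mathcal D]\le E_\nu:=16q\kappa\hat x\sum_{(i,r,r')}2^i\sigma_{\nu,i}(r,r').
\end{equation}

\emph{One fixed split.} The whole block uses one shift $U$. Given the inputs, $|I_\nu|$ is $P_\nu$ times the number of jumps of the rounding map that fall in the union of the input intervals. So its expectation is the measure of that union.

Suppose that all copies use the children $\eta,\zeta$. Go from the input at $u$ to the input at $v$ by changing first $\tf_\zeta$ and then $\tf_\eta$. The first moves stay within $I_\zeta+f_\eta(u)+[-2P_\eta,2P_\eta]$. This set has measure at most $(1+4/\kappa)|I_\zeta|$, because $P_\eta=P_\zeta/\kappa$. The second moves stay within the $\kappa^2$ sets $I_\eta$ of the sub-blocks, translated by the values of $\tf_\zeta(v,\cdot)$. By Observation~\ref{obs:lazy}, the expected number of these values is at most $1+5/\kappa$, and they are independent of $\eta$. Since $\rho_k=\kappa^2\rho_{k+1}$, the expected measure of the union is at most
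\[
(1+5/\kappa)\,\rho_k\,(M_\eta+M_\zeta).
\]

\emph{The recurrence.} Outside $\mathcal D$, we add up this bound over the splits that occur in the block. By Lemma~\ref{lem:pivot}(a) only one split occurs, unless some $A_i$ does. The expected number of additional splits is therefore at most $qN\cdot12q\gamma N^3\le1/\kappa$. As the pivots are independent of the children,
\begin{equation}\label{eq:rec}
M_\nu\le\Pr[\mathcal D]\frac{w_\nu}{\rho_k}+E_\nu+\Bigl(1+\frac7\kappa-\Pr[\mathcal D]\Bigr)\max(M_\eta+M_\zeta),
\end{equation}
where the maximum is over splits whose children live at both $u$ and $v$.

For nodes living at $u$, define $Q_\nu$ by the right side of \eqref{eq:term} if $\nu$ is terminal, and otherwise by
\[
Q_\nu=E_\nu+(1+7/\kappa)\max(Q_\eta+Q_\zeta),
\]
with the maximum over splits whose children live at $u$. By (L2) and induction, $Q_\nu\ge w_\nu/\rho_k$, and every split has $Q_\eta+Q_\zeta\ge w_\nu/\rho_k$. Hence \eqref{eq:rec} gives $M_\nu\le Q_\nu$.

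\emph{Summing up.} The maximizing splits form a plan at $u$, truncated at terminal nodes. At the root, $Q$ is at most $(1+7/\kappa)^{D+J}$ times the sum of the following four contributions.
\begin{itemize}
\item The terms $E_\nu$ belong to at most $DJ$ stages. By (L5) and Lemma~\ref{lem:cand}, they total at most $DJ\cdot16q\kappa\hat x\cdot2qN^2\cdot3pRN\le p\kappa^2\hat x$.
\item Exactly one terminal node has the generation of the root. By (L2) and (L3), its term $w_\nu/\rho_k$ is at most $x_e$ for the main root and at most $2x_e$ for a test root.
\item By (L6), the other terms $w_\nu/\rho_k$ total at most $D(J+1)\,pqNR\,x_e\le p\kappa^2\hat x$.
\item The terms $\theta_{\min}$ total at most $2^{D+J}\theta_{\min}\le x_0$.
\end{itemize}
For a test root this gives at most $2(2+2\kappa^2)\hat x\le\kappa^3\hat x$. For the main root $p=\kappa^{-3}$, and it gives $(1+7/\kappa)^{D+J}(1+2/\kappa)\hat x\le(1+\eps/4)\hat x$.
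\end{proof}

\subsection{Deleting the edges}\label{sub:alg}

Both algorithms use the side constraint $\sum_ec_ex_e\le B$. Every soft edge costs at most $B$, so it implies $\sum_ec_e(x_e+x_0)\le(1+1/\kappa)B$.

\begin{theorem}\label{thm:graph}
Given an undirected graph, vertices $s,t$, a budget $B$ and $\eps$, we can find in randomized polynomial time an edge set $F$ with $c(F)\le(1+\eps)B$ and $\SP_F(s,t)\ge\OPT/(\eps^{-1}\log m)^{O(1)}$.
\end{theorem}
\begin{proof}
An optimal solution, with the distances from $s$ truncated at $L$, is a labeling with $g(s)=0$ and $g(t)=L$. Apply Lemma~\ref{lem:lp} and round the main root. Draw one threshold $T$ uniformly from $(2\gamma\rho_0,\rho_0-2\gamma\rho_0)$, and let $S_\tau=\{v:\tf(v,\tau)<T\}$. By \eqref{eq:err}, each $S_\tau$ contains $s$ and not $t$. Let $F$ consist of all soft edges in the cuts $\delta(S_\tau)$.

A soft edge is in $F$ only if $T$ falls in its set $I_\nu$ at the main root. By Lemma~\ref{lem:soft}(b),
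\[
\E c(F)\le\frac{(1+\eps/4)(1+1/\kappa)}{1-4\gamma}\,B\le(1+\eps/2)B .
\]
So $c(F)\le(1+\eps)B$ with probability at least $\eps/4$.

An $s$-$t$ path avoiding $F$ crosses each of the $\kappa^{2D}$ cuts by a hard edge. By Lemma~\ref{lem:hard}, except with probability $2ne^{-\kappa}\le\eps/8$, no hard edge lies in more than $\kappa^5$ cuts. The path then has length at least $\kappa^{2D-5}=L/\kappa^{14}$, which means at least $\Lambda/(2\kappa^{14})$ in the original graph. We repeat, and keep the best result of cost at most $(1+\eps)B$.
\end{proof}

\begin{theorem}\label{thm:pairs}
There is $\alpha=\log^{O(1)}m$ with the following property. Suppose that deleting edges of cost at most $B$ can put all given pairs $(s_j,t_j)$ at distance at least $\Lambda$. Then in randomized polynomial time we can find edges of cost at most $\alpha B$ whose deletion puts all the pairs at distance at least $\Lambda/\alpha$.
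\end{theorem}
\begin{proof}
Take $\eps=1/2$ and $i=\lceil\log\kappa\rceil$. Let $F^*$ be a solution, and apply Lemma~\ref{lem:bourgain} to $d=\min\{\SP_{F^*},L\}$. Then $F^*$ and $g=d(\cdot,A)$ form a random labeling.

For each pair, $|g(s_j)-g(t_j)|=\Omega(L/\log n)$ with probability $\Omega(1/\log n)$. In that event, for any $r$, one of the two labels is more than $(q+1)\rho_1$ away from $g(r)$, because $\rho_1=L/\kappa^5$. At that label $h_{0,i,r}=2^i\ge\kappa$. So we may add the side constraints
\[
H_{0,i,r}(s_j)+H_{0,i,r}(t_j)\ge2N+1\qquad\text{for all }j,r .
\]
By Lemma~\ref{lem:cand}, $s_j$ and $t_j$ then have no common candidate at $(0,i)$.

Compute the level-$i$ pivots of the main root, and delete every soft edge whose ends get different pivots in some copy. By Lemma~\ref{lem:soft}(a), the expected cost is at most $4\kappa^7B$. In every copy, the pivot changes along a hard edge of each remaining $s_j$-$t_j$ path. By Lemma~\ref{lem:hard}, with high probability all such paths have length at least $L/\kappa^{14}$. Markov's inequality and repetition give the theorem with $\alpha=2\kappa^{14}$.
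\end{proof}

\section{Keeping the budget in planar graphs}\label{sec:planar}

We look at a small range of distances from $s$ in an optimal solution. The deleted edges that span the whole range will be paid for at their exact cost, by a shortest walk in the dual graph. The gaps between them are closed by Theorem~\ref{thm:pairs}. We choose the range so that the edges it does not need pay for the loss in closing the gaps. Dual circuits with a parity condition are familiar from planar flow interdiction~\cite{zenklusen}.

Let $G$ be a plane graph. Let $G^+$ be $G$ with an additional undeletable edge $e_0=st$ of length $0$; it need not be planar. We add edge sets modulo $2$. Say that $F$ \emph{protects} an edge set $z$ \emph{at length $y$} if every closed walk in $G^+-F$ that uses edges of $z$ an odd number of times has length at least $y$. The following facts are immediate.

\begin{observation}\label{obs:protect}
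The set $\{e\}$ protects $\{e\}$ at every length. If $F$ protects $z$ and $F'$ protects $z'$, both at length $y$, then $F\cup F'$ protects $z+z'$ at length $y$. Adding a cut of $G^+$ to $z$ does not affect protection. If $F$ protects $\{e_0\}$ at length $y$, then $\SP_F(s,t)\ge y$.
\end{observation}

\begin{lemma}\label{lem:protect}
There is $\alpha=\log^{O(1)}m$ such that, if $z$ can be protected at length $y$ for cost $b\le B$, we can protect it at length $y/\alpha$ for cost at most $\alpha b$, without knowing $b$.
\end{lemma}
\begin{proof}
Take two copies of each vertex and edge of $G^+$, and let the edges of $z$ switch between the copies. Protection means that the two copies of each vertex are far apart, and it costs at most $2b$ in this graph. Test the empty set, and run Theorem~\ref{thm:pairs} with the budgets $1,2,4,\dots$ up to $4B$. Project the cheapest successful answer to $G$.
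\end{proof}

Fix an $s$-$t$ path in $G$. The \emph{parity} of a walk in the dual of $G$ is the parity of the number of times it crosses this path. We identify a dual walk with the sum of the edges it crosses. A closed dual walk is a cut of $G$, and this cut separates $s$ from $t$ exactly when the parity is odd. So an even closed walk is a cut of $G^+$, and an odd one is a cut of $G^+$ plus $\{e_0\}$. In particular, protection of a dual walk depends only on its two end faces and its parity.

Let $\mu=\lceil8\alpha\ln B\rceil+3$, with $\alpha$ from Lemma~\ref{lem:protect}, and let $\Lambda\le\OPT$ be the target.

\begin{lemma}\label{lem:window}
There is an odd closed dual walk consisting of single edges $e_j$ and walks $Q_j$ such that each $Q_j$ can be protected at length $\Lambda/\mu$ for some cost $b_j$, and $\sum_jc_{e_j}+\alpha\sum_jb_j\le B$.
\end{lemma}
\begin{proof}
Let $F^*$ be optimal and put $\pi=\SP_{F^*}(s,\cdot)$. For $y\in[0,\Lambda)$, let $S_y$ be the complement of the component of $t$ in $G-\{v:\pi(v)\le y\}$. The sets $S_y$ increase with $y$. Both $S_y$ and its complement are connected, so $\delta(S_y)$ is a simple dual cycle, and it is odd. For each edge $e$, the set $Y_e=\{y:e\in\delta(S_y)\}$ is a half-open interval. If $e\notin F^*$, its length is at most $\ell_e$.

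\emph{Choosing the range.} Divide $[0,\Lambda)$ into $\mu$ equal half-open ranges. With respect to a range, call $e\in F^*$ \emph{wide} if $Y_e$ contains it, \emph{unused} if $Y_e$ misses it, and \emph{partial} otherwise. Let $a_i$ be the cost of the edges of $F^*$ whose nonempty interval starts in range $i$, and $a'_i$ the cost of those whose interval ends there.

If $2\alpha a_i>\sum_{i'>i}a_{i'}$, then at $i$ the suffix sum grows by a factor of at least $1+1/(2\alpha)$ and is at least $1$. This happens for at most $1+4\alpha\ln B$ indices. The same bound holds for the condition $2\alpha a'_i>\sum_{i'<i}a'_{i'}$. Take a range for which neither condition holds. Its partial edges cost at most $a_i+a'_i$, and both sums count only unused edges. Hence
\[
c(\text{wide})+\alpha\,c(\text{partial})\le c(\text{wide})+c(\text{unused})\le B .
\]

\emph{Splitting the cycle.} Let $S$ be the first and $S'$ the last of the sets $S_y$ in this range. The wide edges $e_j$ lie on the dual cycle $\delta(S)$ and divide it into paths $Q_j$, which may be empty. If there is no wide edge, the whole cycle is $Q_1$.

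Each component $X$ of $G[S'\setminus S]$ has an edge to $S$, since $S'$ is connected. All such edges lie in a single $Q_j$. Otherwise two of them and a path in $X$ would form a chord of the disk bounded by $\delta(S)$, with a wide edge on each side. But each wide edge has an end in the complement of $S'$, which lies in this disk, is connected and avoids $X$.

Let $X_j$ be the union of the components attached to $Q_j$. Let $\mathcal E_j$ consist of $Q_j$ and all edges incident to $X_j$. The sets $\mathcal E_j$ are disjoint and contain no wide edge. For $y$ in the range we have $\delta(S_y)=\delta(S)+\sum_j\delta(X_j\cap S_y)$, and therefore
\[
\delta(S_y)\cap\mathcal E_j=Q_j+\delta(X_j\cap S_y).
\]
The last term is a cut of $G^+$, since $s,t\notin X_j$. So a closed walk that uses $Q_j$ an odd number of times meets $\delta(S_y)\cap\mathcal E_j$ for every $y$ in the range. If it avoids the partial edges of $\mathcal E_j$, then the intervals $Y_e$ of its edges outside $F^*$ cover the range, and its length is at least $\Lambda/\mu$. Thus the partial edges of $\mathcal E_j$ protect $Q_j$, and we let $b_j$ be their cost.
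\end{proof}

\paragraph{Algorithm.} For each pair of faces and each parity, take a dual walk of that kind and apply Lemma~\ref{lem:protect} with $y=\Lambda/\mu$. Form a graph on the faces with one link for each successful call, weighted by the cost of the set found. Add every dual edge $e$ as a link of weight $c_e$, with protecting set $\{e\}$. Find a cheapest closed walk of odd parity, by shortest paths on pairs of a face and a parity. Output the union of the protecting sets along it.

By Lemma~\ref{lem:window}, the output costs at most $B$. By Observation~\ref{obs:protect}, it protects $\{e_0\}$ at length $\Lambda/(\alpha\mu)$. This proves the following.

\begin{theorem}\label{thm:planar}
Given an undirected planar graph, vertices $s,t$ and a budget $B$, we can find in randomized polynomial time an edge set $F$ with $c(F)\le B$ and $\SP_F(s,t)\ge\OPT/(\log^{O(1)}m\cdot\log2B)$. In particular, the $k$ most vital edges have a polylogarithmic approximation.
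\end{theorem}

\section{Barriers in polygons with holes}\label{sec:polygons}

Recall that the zones have side $2r_0$. If $B\ge8r_0$, we wall in the zone of $s$. So assume $B<8r_0$. Then $|st|>B/4$, and no closed curve in a barrier set of length at most $B$ surrounds $s$ or $t$. Additive errors of order $B$ in the distance are now harmless, and up to such errors only the topology of the barriers matters.

\begin{lemma}\label{lem:detour}
If a polygonal $s$-$t$ path $\pi$ is homotopic in $P$ to a path avoiding $W$, then $\SP_W(s,t)\le|\pi|+2|W|$.
\end{lemma}
\begin{proof}
Take a thin neighborhood of $W$ that misses the second path. Its frontier in $P$ consists of disjoint arcs and loops, of total length at most $2|W|$ plus an arbitrarily small amount. In the universal cover of $P$, the ends of a lift of $\pi$ lie in one component $\Omega$ of the complement of the lifted neighborhood. Each lifted frontier curve separates the cover. So whenever the lift of $\pi$ leaves $\Omega$, it returns through the same curve, and we can follow that curve instead. The projection of the result avoids $W$ and lies in the union of $\pi$ and the frontier. Take a simple $s$-$t$ path within it.
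\end{proof}

Say that $W$ \emph{deforms into} $W'$ if a homotopy in $P\setminus\{s,t\}$ moves $W$ into $W'\cup\partial P$, while points of $\partial P$ stay on $\partial P$.

\begin{lemma}\label{lem:deform}
If $W$ deforms into $W'$, then $\SP_W(s,t)\le\SP_{W'}(s,t)+2|W|$.
\end{lemma}
\begin{proof}
Let $\pi$ be a polygonal $s$-$t$ path in the interior of $P$ that avoids $W'$. Suppose that the lift of $W$ separates the ends of a lift $\tilde\pi$. Consider the region containing the start of $\tilde\pi$, and the lifted barrier edges that have this region on exactly one side. They form a locally finite cycle modulo $2$, relative to the boundary, which crosses $\tilde\pi$ an odd number of times. The lifted homotopy moves points a bounded distance and avoids the ends of $\tilde\pi$, so it preserves this parity. Then $\pi$ meets $W'$, a contradiction. Hence Lemma~\ref{lem:detour} applies to $\pi$.
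\end{proof}

Triangulate $P^\circ$ and overlay a square grid of mesh $\eps B/(Cm)$, for a large constant $C$. The resulting cells are convex. Call their corners within distance $4B$ of a vertex of $P^\circ$ the \emph{sites}. There are $(m/\eps)^{O(1)}$ sites, and they can be listed without building the whole grid.

\begin{lemma}\label{lem:sites}
For every barrier set $W$ with $|W|\le B$, there is a barrier set $W'$ made of segments between sites with $|W'|\le(1+\eps)B$ and $\SP_W(s,t)\le\SP_{W'}(s,t)+4B$.
\end{lemma}
\begin{proof}
First drop the components of $W$ that do not touch $\partial P$. They surround neither $s$ nor $t$, so a path can walk around them, and the distance falls by at most $2B$. All further changes are deformations, which together lose at most another $2B$ by Lemma~\ref{lem:deform}.

View $W\cup\partial P$ as a plane graph, whose \emph{arcs} meet at \emph{junctions} of degree at least three. Retract dangling arcs. While some face in $P$ is a disk containing neither $s$ nor $t$, remove an arc separating it from another face in $P$, by pushing the arc across the disk. Every component of the graph still contains a component of $\partial P$. So $O(m)$ faces remain, and by Euler's formula $O(m)$ arcs.

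Suppose that a component of the remaining barriers has a point $y$ farther than $3B$ from every vertex of $P^\circ$. In the disk of radius $3B$ around $y$, the part of $P^\circ$ containing $y$ is convex and bounded by chords. A chord within distance $B$ of $y$ cuts off more than a third of the circle, so the component touches at most two chords. It therefore deforms either into $\partial P$ or into a single segment, no longer than itself, between two edges of $P$. Slide this segment parallel to itself, without lengthening it, until it contains a vertex of $P^\circ$.

Now all ends of arcs are within $3B$ of a vertex. Move each to a corner of its cell, along $\partial P$ if it lies on $\partial P$, and drag the arcs along. For large $C$ this adds at most $\eps B$ to the length. Finally, replace each arc by the shortest homotopic path in $P^\circ$, which bends only at vertices.
\end{proof}

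\paragraph{The planar graph.} Form the arrangement of all segments in $P^\circ$ of length at most $2B$ between sites, omitting their parts on $\partial P$. Let $A$ be its number of edges. Cut each edge into as few equal \emph{pieces} of length at most $B/A$ as possible.

At the midpoint of each piece put two vertices, one on each side. Join them by an edge of length $0$ whose cost is the length of the piece. Inside each face of the arrangement, join all pairs of its vertices, including $s$ and $t$, by undeletable shortest paths within the face. Add vertices where these paths meet. This gives a planar graph of size $(m/\eps)^{O(1)}$.

\begin{lemma}\label{lem:graph}
Let $F$ be a set of deletable edges and $W$ the union of their pieces. Then
\[
\SP_W(s,t)\le\SP_F(s,t)\le\SP_W(s,t)+B+|W| .
\]
\end{lemma}
\begin{proof}
A path of the graph avoiding $F$ can be perturbed to avoid $W$, which gives the first inequality.

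Conversely, take a polygonal path avoiding $W$ and the vertices of the arrangement. A \emph{run} is a maximal sequence of undeleted pieces on one edge of the arrangement. By shortcutting alongside runs, we may assume that the path crosses each run at most once. Moving a crossing to the midpoint of its piece adds at most the length of the piece. An edge of the arrangement has at most one more run than it has deleted pieces. So in total we add at most $A\cdot B/A+|W|$.
\end{proof}

\begin{theorem}\label{thm:polygon}
Given a polygonal domain with $m$ vertices and any number of holes, points $s,t$ with protected zones, a budget $B$ and $\eps$, we can find in randomized polynomial time a barrier set $W$ with $|W|\le(1+\eps)B$ and $\SP_W(s,t)\ge\OPT/\log^{O(1)}(m/\eps)$.
\end{theorem}
\begin{proof}
In the planar graph, round the lengths to rationals within a factor of $2$. Round the costs up to multiples of $\eps B$ divided by the number of pieces. In this unit, the budget $(1+2\eps)B$ is $(m/\eps)^{O(1)}$. By Lemmas~\ref{lem:sites} and~\ref{lem:graph}, it suffices for distance $\OPT-4B$.

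Theorem~\ref{thm:planar} and Lemma~\ref{lem:graph} give a barrier set $W$ with $|W|\le(1+2\eps)B$ and
\[
\OPT\le4B+\log^{O(1)}(m/\eps)\cdot\bigl(\SP_W(s,t)+3B\bigr).
\]
Since $\SP_W(s,t)\ge|st|>B/4$, the theorem follows after halving $\eps$.
\end{proof}

\section{Conclusion}

We gave polynomial-time polylogarithmic approximations for most vital edges in undirected graphs and for most vital barriers of bounded total length. In general graphs our algorithm exceeds the budget by a factor of $1+\eps$, and we do not know how to avoid this. The rounding also needs undirected edges, because the choice of pivots is not monotone in the labels.

For barriers of prescribed lengths, such as the unit barriers of~\cite{klps}, one barrier can close many unrelated passages for a single price. The reduction of Section~\ref{sec:polygons} does not cover that version. Finally, Lee's lower bound concerns general graphs, so a constant-factor approximation remains possible in planar graphs and polygonal domains.

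\end{document}
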